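\documentclass[a4paper,12pt]{amsart}
\usepackage{amsfonts,amsthm,amssymb,amsmath,enumerate,a4wide}

\newtheorem{lemma}{Lemma}
\newtheorem{thm}{Theorem}
\theoremstyle{remark}
\newtheorem*{rmks}{Remarks}

\newcommand{\ve}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cQ}{\mathcal{Q}}
\allowdisplaybreaks

\begin{document}
\title{The limit law of the minimal gap for squares and rectangular boxes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for random $\alpha$ the minimal gap of $\{n^2\alpha \bmod 1,\ n\le N\}$, suitably normalized, converges in distribution to an exponential variable. We prove the same for the minimal gap between the first $N$ Dirichlet eigenvalues of a random rectangular box in any dimension $d\ge3$, with a normalization that depends on the box only through its volume. In both cases the smallest gaps converge to a Poisson process once rational multiples are discarded. The scale differs from that of independent points by a power of the density of the multiplication table. The proof evaluates no correlation of order higher than two. Instead it combines upper bounds from a sieve with the symmetries of the problem and a sampling argument.
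\end{abstract}

\maketitle

\section{Introduction and statement of results}

Let $(a_n)_{n\ge1}$ be an increasing sequence of positive integers, let $\|\cdot\|$ be the distance to the nearest integer, and put
$$
\delta_{\min}^{\alpha}(N)=\min\big\{\|(a_m-a_n)\alpha\|:\ 1\le n<m\le N\big\}.
$$
For $N$ independent uniform points on the circle, $N^2$ times the minimal gap converges in distribution to a standard exponential variable. The metric theory of minimal gaps asks how much of this survives when the only source of randomness is $\alpha$. Rudnick \cite{rud} showed that $\delta_{\min}^{\alpha}(N)=N^{-2+o(1)}$ for almost all $\alpha$ if the sequence has nearly minimal additive energy, and Regavim \cite{reg} studied real-valued sequences. Aistleitner, El-Baz and Munsch \cite{aem} identified the size of the difference set as the governing quantity.

The central example is $a_n=n^2$. Its pair correlation is Poissonian for almost all $\alpha$ by a theorem of Rudnick and Sarnak \cite{rs}, and Rudnick, Sarnak and Zaharescu \cite{rsz} conjectured the same for all local statistics. Write\footnote{Here $\log_2x=\log\log x$. We write $\tau$ for the divisor function, $\varphi$ for Euler's function, and $P(y)$ for the product of the primes up to $y$.}
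$$
\rho(x)=(\log x)^{-c}(\log_2x)^{-3/2},\qquad c=1-\frac{1+\log\log2}{\log 2}=0.08607\ldots
$$
By Ford's work on the multiplication table \cite{ford}, the set $\cQ_N=\{m^2-n^2:1\le n<m\le N\}$ has $\asymp N^2\rho(N)$ elements (see \cite{aem}). It is shown in \cite{aem} that for almost all $\alpha$ and all large $N$
$$
(\log N)^{c-1-\ve}\le N^2\delta_{\min}^\alpha(N)\le(\log N)^{2+2c+\ve}.
$$
Such bounds come from first and second moments. The distribution of the minimal gap depends on correlations of every order, and to our knowledge it has not been determined before.

There is one evident obstruction to Poissonian behavior, noted in \cite{bbrr}: a small gap tends to be accompanied by some of its multiples. We therefore call an element of a finite set of positive reals \emph{primitive} if no smaller element of the set is a rational multiple of it. The minimum is always primitive. Our first theorem says that this is the only obstruction. Let $k_N(n)$ be the least $k\ge1$ with $kn\in\cQ_N$, or $\infty$ if there is none.

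\begin{thm}\label{th1}
Let $a_n=n^2$, let $\alpha$ be uniformly distributed in $[0,1]$, and put
$$
M(N)=2\sum_{n\ge1}\frac{\varphi(n)}{n\,k_N(n)}.
$$
Then $M(N)\asymp N^2\rho(N)$, and for every $x\ge0$
$$
\lim_{N\to\infty}\mathbb{P}\big(M(N)\,\delta_{\min}^{\alpha}(N)>x\big)=e^{-x}.
$$
Moreover, the primitive elements of $\{M(N)\|q\alpha\|:q\in\cQ_N\}$ converge in distribution to a Poisson process of intensity one on $[0,\infty)$.
\end{thm}

\begin{rmks}\mbox{}
\begin{enumerate}[(i)]
\item The weights in $M(N)$ are those of the Catlin-type series in \cite[Theorem 3]{aem}. There they decide a zero-one law. Here they give the exact scale of the minimal gap.
\item The proof uses only that $\cQ_N$ is a subset of positive relative density of a multiplication table of side $\asymp N$. The theorem holds for every sequence whose positive differences have this property.
\end{enumerate}
\end{rmks}

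Our second result concerns Laplace eigenvalues. For $\alpha\in(0,\infty)^d$ let $\lambda_1\le\lambda_2\le\dots$ be the numbers
$$
\alpha_1m_1^2+\dots+\alpha_dm_d^2,\qquad m_1,\dots,m_d\ge1.
$$
They form the Dirichlet spectrum of a box with sides $\pi/\sqrt{\alpha_i}$. Put
$$
\delta_{\min}^{(\alpha)}(N)=\min\{\lambda_{k+1}-\lambda_k:\ 1\le k<N\}.
$$
Berry and Tabor \cite{bt} predicted Poissonian local statistics for generic $\alpha$. The pair correlation was treated by Sarnak \cite{sar} and by Eskin, Margulis and Mozes \cite{emm} for flat two-dimensional tori, and by Kim, Marklof and Welsh \cite{kmw} in dimension three. Blomer, Bourgain, Radziwi{\l}{\l} and Rudnick \cite{bbrr} began the study of the minimal gap for $d=2$ and found that it is influenced by the multiplication table; see \cite{aem,br} for further results. For random matrices the limit law of the smallest gap is known \cite{bb}. We are not aware of such a law for a box of any fixed dimension.

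\begin{thm}\label{th2}
Let $d\ge3$. There are numbers $M_d(N)\asymp N^{2-2/d}\rho(N)^d$ such that, for every random $\alpha\in(0,\infty)^d$ with an absolutely continuous law and every $x\ge0$,
$$
\lim_{N\to\infty}\mathbb{P}\left(\frac{M_d(N)\,\delta_{\min}^{(\alpha)}(N)}{(\alpha_1\cdots\alpha_d)^{1/d}}>x\right)=e^{-x}.
$$
With the same normalization, the primitive elements of $\{\lambda_k-\lambda_j:1\le j<k\le N\}$ converge in distribution to a Poisson process of intensity one on $[0,\infty)$.
\end{thm}

\begin{rmks}\mbox{}
\begin{enumerate}[(i)]
\item Independent levels with the same mean density have a minimal gap of order $N^{2/d-2}$. So the Poisson model predicts the correct law, but it underestimates the scale by a factor of order $(\log N)^{dc}(\log_2N)^{3d/2}$.
\item We do not give an elementary asymptotic formula for $M(N)$ or $M_d(N)$. The work of Green and Sawhney \cite{gs} suggests that such a formula would contain an oscillating factor.
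\item We have not been able to treat $d=2$; see Section \ref{s:comm}. Nor do we prove anything new about gaps of average size.
\end{enumerate}
\end{rmks}

\section{Proof of Theorems \ref{th1} and \ref{th2}, part 1: The multiplication table}

\subsection{Outline and heuristics}

A small gap is a small value of a linear form at an integer vector, some of whose coordinates must lie in a multiplication table. At the scale of the minimal gap a growing number of lattice points compete, and each is admissible with small probability. If these events were independent, the admissible points would form a Poisson process. But admissibility depends on large prime factors, and a sieve cannot determine their joint distribution.

We settle for an upper bound. After discarding few integers, we show that the $k$-point correlations exceed the Poissonian ones by a factor of at most $(Ck^a)^k$, with an explicit small $a$. We then use symmetries to place each point of a large configuration in many different windows, all with the same statistics. Suppose these statistics were not Poissonian. Then a small random sample of the configuration would confine many of the remaining points to a very small set. The upper bound rules this out.

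\subsection{Counting estimates and auxiliary lemmas}

Let $X$ be large and write $\rho=\rho(X)$. For fixed $A\ge2$ let $\cT=\cT_A$ be the set of products $uv$ with $1\le u,v\le A\sqrt X$. By \cite[Theorems 1 and 2]{ford}, if $y_0\le y\le\sqrt x$ and $x/(\log 2y)^{10}\le h\le x$, then $\asymp h\rho(y)$ integers in $(x-h,x]$ have a divisor in $(y,2y]$. Splitting $n$ and its smaller factor into dyadic ranges gives
\begin{equation}\label{small}
\#\{n\in\cT:n\le tX\}\ll t^{9/10}\rho X\qquad(t>0).
\end{equation}
(For $t\le\rho^{10}$ this is trivial.) Similarly, for fixed $\eta>0$, any interval $I\subset[\eta X,A^2X]$ of length at least $X/\log X$, and any $e\ge1$,
\begin{equation}\label{div}
\#\{n\in\cT\cap I:\ e\mid n\}\ll e^{-3/4}\rho|I|+1.
\end{equation}
This is trivial for $e>\rho^{-4}$. Otherwise write $n/e=(u/e_1)(v/e_2)$ with $e_1e_2=e$, and apply Ford's estimate to $n/e$ for each of the $\tau(e)$ factorizations.

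As in \cite{ford}, we measure the spread of the divisors of $a$ by
$$
L(a)=\operatorname{meas}\bigcup_{e\mid a}[\log e,\log e+1].
$$
Clearly $L(a)\le L(ab)\le\tau(b)L(a)$ and $L(a)\le1+\log a$. Throughout, $s=0.55$. We state three lemmas and then prove them.

\begin{lemma}\label{l:mom}
Let $g\ge0$ be multiplicative with $g(p)=1/p+O(1/p^2)$. Then
$$
\sum_{a\mid P(y)}g(a)\left(\frac{L(a)}{\log y}\right)^s\ll\rho(y)\log y.
$$
\end{lemma}

For $j\ge1$ put $y_j=X^{2^{-j}}$ and $U_j=2^{j/100}$. Let $a_j(n)$ be the largest divisor of $n$ composed of primes $p\le y_j$. Let $a_j^\flat(n)$ be the product of the primes $p\mid n$ with $4^j<p\le y_j$. Let $J$ be minimal with $U_J\ge(\log_2X)^2$, and note that $\rho(y_j)\ll2^{cj}\rho$ for $j\le J$. Given a large constant $j_0$, we call $n$ \emph{$j_0$-regular} if
\begin{equation}\label{reg}
a_j(n)\le y_j^{U_j}\quad\text{and}\quad L(a_j^\flat(n))\ge2^{-j/5}\log y_j\qquad\text{for all }j_0\le j\le J.
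\end{equation}

\begin{lemma}\label{l:reg}
The number of $n\in\cT$ with $n\ge\eta X$ which are not $j_0$-regular is $\ll_{A,\eta}(2^{-j_0/500}+o(1))\rho X$.
\end{lemma}

The third lemma is needed only for Theorem \ref{th2}. For a positive integer $n$ put
$$
\sigma(n)=\max\Big\{\frac{2uv}{u^2+v^2}:\ uv=n,\ u\ne v,\ u\equiv v \bmod 2\Big\}.
$$
Put $\sigma(n)=0$ if this set is empty or if $n$ is not an integer. Then $n/\sigma(n)$ is the least value of $m^2+m'^2$ subject to $m^2-m'^2=n$ and $m,m'\ge1$. Attach to $n$ the mark $\mathbf m(n)=(\sigma(rn))_{r\in\mathbb{Q}_{>0}}$. Let $\mathcal M$ be the locally compact space of all $(\sigma_r)\in[0,1]^{\mathbb{Q}_{>0}}$ with $\sigma_1>0$. By \eqref{small}, the measures
$$
\varpi_X=\frac1{\rho X}\sum_{\sigma(n)>0}\delta_{(n/X,\,\mathbf m(n))}
$$
are uniformly bounded on compact subsets of $(0,\infty)\times\mathcal M$.

\begin{lemma}\label{l:dil}
Every vague limit point of $\varpi_X$ as $X\to\infty$ is the product of Lebesgue measure and a measure $\varpi$ on $\mathcal M$.
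\end{lemma}

\begin{proof}[Proof of Lemma \ref{l:mom}]
We use the random walk that underlies \cite{ford} and \cite{gs}. We may assume that $a$ is odd. Let $n$ be minimal with $2^n\ge\log y$. For $1\le i\le n$ let $b_i$ be the number of primes $p\mid a$ with $2^{i-1}<\log p\le2^i$. Put
$$
S_i=i-(b_1+\dots+b_i),\qquad R_i=1+\sum_{j\le i}b_j2^{j-i}.
$$
Splitting $a$ after the $i$-th block gives
$$
2^{-n}L(a)\le L^*(b):=\min_{0\le i\le n}2^{-(S_n-S_i)}R_i.
$$
The sum of $g(p)$ over the $i$-th block is at most $\log2+\ve_i$, where $\ve_i\ge0$ and $\sum\ve_i\ll1$. So the sum in the lemma is
$$
\ll\sum_bL^*(b)^s\prod_i\frac{(\log2+\ve_i)^{b_i}}{b_i!}.
$$
Increasing one $b_i$ by one at most doubles $L^*$. By the binomial theorem we may therefore delete the $\ve_i$, at the cost of a factor $\exp(2\sum\ve_i)$. What remains equals
$$
(e\log2)^n\,\E\big[\theta^{S_n}L^*(b)^s\big],\qquad\theta=1/\log2,
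$$
where now the $b_i$ are independent Poisson variables of mean one. As $(e\log2)^n\asymp(\log y)^{1-c}$, we must show that the expectation is $O(n^{-3/2})$.

A centered random walk $(T_m)$ of finite positive variance, started at $x\ge0$, stays non-negative up to time $m$ and ends in $[u,u+1]$ with probability $\ll(1+x)(1+u)(1+m)^{-3/2}$; see \cite[Appendix]{as}. Hence for fixed $\theta'>1$
\begin{equation}\label{ballot}
\E_x\big[\theta'^{-T_m};\ T_0,\dots,T_m\ge0\big]\ll(1+x)(1+m)^{-3/2}.
\end{equation}
Decomposing at a minimum of $S$, we bound our expectation by
$$
\sum_{i=0}^n\E\big[\theta^{S_i}R_i;\ S_0,\dots,S_{i}\ge S_i\big]\ \E\big[(2^s/\theta)^{-S_{n-i}};\ S_0,\dots,S_{n-i}\ge0\big].
$$
Since $2^s>1.46>\theta$, the second factor is $\ll(1+n-i)^{-3/2}$. In the first factor put $T_j=S_{i-j}-S_i\ge0$. Then $b_{i-j+1}\le1+T_j$, so $R_i\le3+\sum_{j\le i}2^{1-j}T_j$. By the Markov property at time $j$ and \eqref{ballot}, the first factor is
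$$
\ll\sum_{0\le j\le i}2^{-j}(1+j)(1+i-j)^{-3/2}\ll(1+i)^{-3/2}.
$$
Summing over $i$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:reg}]
Let $a,y\le X^{1/10}$. We claim that the number of $n=ar\in\cT$ with $n\ge\eta X$ and $(r,P(y))=1$ is
\begin{equation}\label{rough}
\ll\frac{X\,L(a)}{a(\log y)^2}.
\end{equation}
Indeed, $n$ has a divisor $er_1\asymp\sqrt X$ with $e\mid a$ and $r_1\mid r$. So $\log r_1$ lies in a union of $O(L(a))$ unit intervals. By the standard sieve bound, each of these contributes $O(1/\log y)$ to $\sum1/r_1$, and there are $O(X/(ar_1\log y))$ choices for $r/r_1$.

Suppose that the first condition in \eqref{reg} fails, and let $j$ be the largest index for which it does. If $j=J$, there are $\ll X\exp(-c_0U_J)=o(\rho X)$ such $n$, with an absolute $c_0>0$, by \cite[Theorem 07]{ht}. If $j<J$, then $a=a_{j+1}(n)\le y_j^{0.51U_j}$. So $n/a$ is divisible by a product $b$ of $t=\lceil0.49U_j\rceil$ primes from $(y_{j+1},y_j]$, counted with multiplicity. We have
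$$
L(ab)\le2^tL(a),\qquad L(a)\ll U_j\log y_{j+1},\qquad\sum_b\frac{4^t}{b}\le\prod_{y_{j+1}<p\le y_j}\Big(1-\frac4p\Big)^{-1}\ll1.
$$
Apply \eqref{rough} to $ab$ and $y_{j+1}$. Then sum over $a$ by Lemma \ref{l:mom}, taking $g(p)=\sum_{k\ge1}kp^{-k}$ to allow for prime powers. This gives $\ll2^{-t}U_j2^{cj}\rho X$ integers, which is acceptable after summing over $j\ge j_0$.

Now suppose that the first condition always holds and the second fails at $j$. Write $a_j(n)=a^\flat e$ with $a^\flat=a_j^\flat(n)$. Then
$$
\frac{L(a_j(n))}{\log y_j}\le\tau(e)\,2^{-(1-s)j/5}\left(\frac{L(a^\flat)}{\log y_j}\right)^s.
$$
Every prime factor of $e$ divides $a^\flat$ or is at most $4^j$, so $\sum_e\tau(e)/e\ll j^2\prod_{p\mid a^\flat}(1-1/p)^{-2}$. By \eqref{rough} and Lemma \ref{l:mom} there are $\ll j^22^{(c-0.09)j}\rho X$ such integers. As $0.09-c>1/500$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:dil}]
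Fix $t>0$ and a compactly supported Lipschitz function $F$ that depends on finitely many coordinates. It suffices to prove
\begin{equation}\label{dil}
\sum_nF\big(n/(tX),\mathbf m(n)\big)=t\sum_nF\big(n/X,\mathbf m(n)\big)+o(\rho X).
\end{equation}
Fix a large $j$ and put $\ve=2^{-0.99j}$. By Lemma \ref{l:reg} we may restrict both sums to those $n$ with $a=a_j(n)\le X^\ve$, with an error $O(2^{-j/500}\rho X)$. Write $n=ap_1\cdots p_k$ with primes $p_i>y_j$, so that $k\ll2^j$. Repeated primes contribute $O(X/y_j)$. For distinct primes put $u_i=\log p_i$. For each relevant $r$, the number $rn$ is an integer if and only if $ra$ is, and then
$$
\sigma(rn)=\max\operatorname{sech}\big(\log(e^2/(ra))\pm u_1\pm\dots\pm u_k\big).
$$
The maximum is over all signs and all $e\mid ra$ with $e\equiv ra/e\bmod2$. This is a Lipschitz function of $u$. By the prime number theorem we may replace the sum over the primes by an integral against
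$$
\frac1{k!}\exp(u_1+\dots+u_k)\prod_i\frac{du_i}{u_i},\qquad u_i>\log y_j,
$$
with an error $O_j(X/(a\log^3X))$.

In the integral for the left side of \eqref{dil}, replace $u$ by $(1+\zeta)u$, where $\zeta=\log t/\log(X/a)$. This preserves $\prod du_i/u_i$ and multiplies $\exp(\sum u_i)$ by $t+O(1/\log X)$. The change in the domain contributes $O_j(X/(a\log^2X))$. Since $\sum1/a\ll\log X$, all these errors sum to $o(\rho X)$. Finally,
$$
\operatorname{sech}(w+(1+\zeta)v)-\operatorname{sech}(w+v)\ll|\zeta|(1+|w|)\qquad(v\ll\log X),
$$
so the relevant marks change by $O(\ve)$. Thus $F$ changes by $O(\ve F_1)$, where $F_1\ge0$ is a fixed function of the same kind that equals one near the support of $F$. Converting back to a sum, we see that $F_1$ has total weight $O(\rho X)$. Letting $j\to\infty$ gives \eqref{dil}.
\end{proof}

\section{Proof of Theorems \ref{th1} and \ref{th2}, part 2: Upper bounds for correlations}\label{s:sieve}

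We treat both problems together. For the squares let $d=2$ and $d'=1$. For boxes let $d'=d\ge3$. Put $\Delta=\rho^{-d'}X^{1-d}$. For $\alpha\in\R^{d-1}$ and $q\in\Z^d$ define
$$
\xi(q)=\frac{(q_1,\dots,q_{d-1})}{X},\qquad t(q)=\frac{\alpha_1q_1+\dots+\alpha_{d-1}q_{d-1}+q_d}{\Delta}.
$$
Put $h=\rho^{-d'/d}$ and $Q=X/h$. Then $h\cdot(\xi(q),t(q))=qb_\alpha$, where
$$
b_\alpha=u_\alpha D_Q\in\SL_d(\R),\qquad D_Q=\operatorname{diag}(Q^{-1},\dots,Q^{-1},Q^{d-1}),
$$
and $u_\alpha$ is the identity matrix with its last column replaced by $(\alpha,1)$. We normalize Haar measure so that $\SL_d(\Z)$ has covolume one.

Call a family of sets $\cV=\cV_X\subset\Z^d$ \emph{tame} if, for some constants $A,\eta,K,j_0$, the following hold. No two elements of $\cV$ are proportional. Every $q\in\cV$ has $\gcd(q)\le K$. The numbers $|q_1|,\dots,|q_{d'}|$ are $j_0$-regular elements of $\cT_A\cap[\eta X,\infty)$. For such a family let $\Xi_X$ be the point process $\{(\xi(q),t(q),q):q\in\cV\}$ in $\R^d\times\widehat\Z^d$, where $\widehat\Z=\prod_p\Z_p$.

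\begin{lemma}\label{l:equi}
There are $B,\vartheta>0$, depending only on $d$, such that for $w\in C_c^\infty(\R^{d-1})$, $F\in C_c^\infty(\SL_d(\R))$, $D\ge1$ and $\gamma_0\in\SL_d(\Z/D\Z)$,
$$
\int w(\alpha)\sum_{\substack{\gamma\in\SL_d(\Z)\\ \gamma\equiv\gamma_0\bmod D}}F(\gamma b_\alpha)\,d\alpha=\frac{\int w\int F}{|\SL_d(\Z/D\Z)|}+O(D^BQ^{-\vartheta}).
$$
The implied constant depends only on $w$, the support of $F$, and the $C^B$ norm of $F$.
\end{lemma}

\begin{lemma}\label{l:sieve}
Let $\cV$ be tame, let $\alpha$ be uniform in a cube, and suppose that $(\alpha,\Xi_X)$ converges in distribution to $(\alpha,\Xi)$ along a sequence $X\to\infty$. There is a constant $C$ such that the following holds for almost every $\alpha$ and all integers $1\le k\le R$. Condition on $\alpha$ and reduce the marks $q$ modulo $P(2R)$. Then the $k$-th factorial moment measure of $\Xi$ is at most $(CR^{d'/5})^k\mu^{\otimes k}$, where $\mu$ is the product of Lebesgue measure and the uniform probability measure on the marks.
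\end{lemma}

\begin{proof}[Proof of Lemma \ref{l:equi}]
This is the usual thickening argument \cite[Section 2.4]{km}. Let $\mathcal P$ be the subgroup of matrices whose last column is a multiple of the last basis vector. The map $p\mapsto D_Q^{-1}pD_Q$ does not expand $\mathcal P$. So replacing $b_\alpha$ by $u_\alpha pD_Q$, and averaging $p$ smoothly over an $\ve$-neighborhood of the identity in $\mathcal P$, changes the left side by $O(\ve)$. The result is a matrix coefficient of $D_Q$ on the principal congruence quotient of level $D$, between functions with Sobolev norms $O((D/\ve)^{O(1)})$. On functions of mean zero such coefficients decay like a fixed power of $Q$, uniformly in $D$. This follows from Selberg's bound \cite{sel} for $d=2$, and from \cite{oh} for $d\ge3$. Take $\ve$ to be a small negative power of $Q$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:sieve}]
Let $j\ge j_0$ be minimal with $2^{0.99j}\ge C_1R$, where $C_1$ is large in terms of $d$. Put $y=y_j$ and
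$$
\nu(n)=\big(2^{j/5}L(a_j^\flat(n))/\log y\big)^s.
$$
This is a function on $\widehat\Z$ which is at least $1$ on regular integers and does not depend on the primes up to $2R$. By Lemma \ref{l:mom} its mean satisfies
\begin{equation}\label{numean}
\E\nu\ll j\,2^{(0.11+c)j}\rho\ll R^{1/5}\rho,
\end{equation}
because $(0.11+c)/0.99<1/5$.

Choose $F\ge0$ in $C_c^\infty(\SL_d(\R))$ such that $\chi(g)=\sum_\gamma F(\gamma g)$ is at most one, and equals one on a large compact set of lattices. By Lemma \ref{l:equi}, the probability that $\chi(b_\alpha)\neq1$ can be made arbitrarily small. Let $w,\psi_1,\dots,\psi_k\ge0$ be smooth and compactly supported, and let $v_i$ be residue vectors modulo $P(2R)$. By Fatou's lemma it suffices to prove that
$$
I=\int w(\alpha)\chi(b_\alpha)\sum_{\substack{q^{(1)},\dots,q^{(k)}\in\cV\\ \text{distinct},\ q^{(i)}\equiv v_i}}\prod_i\psi_i(q^{(i)}b_\alpha/h)\,d\alpha
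$$
satisfies
\begin{equation}\label{goal}
\limsup_{X\to\infty}I\le(CR^{d'/5})^k\int w\ \prod_i\Big(P(2R)^{-d}\int\psi_i\Big).
\end{equation}

Insert the definition of $\chi$ and write $q^{(i)}=x_i\gamma$. The vectors $x_i\in\Z^d$ are pairwise non-proportional, with $|x_i|\ll h$ and $\gcd(x_i)\le K$. Fix $x=(x_1,\dots,x_k)$. The function $F_x(g)=F(g)\prod_i\psi_i(x_ig/h)$ has derivatives bounded uniformly in $x$. We refer to the first $d'$ coordinates of the vectors $x_i\gamma$ as the \emph{entries}. There are $n=kd'$ of them, and we may insert the weight $\prod\nu(\text{entry})$.

Let $z=\frac13\log h$, so that $z\to\infty$ and $P(z)=h^{1/3+o(1)}$. Sort the matrices $\gamma$ by their class modulo $P(z)$ and by the product of the primes in $(z,y]$ dividing each entry. These products $a_1,\dots,a_n$ are at most $y^{U_j}$ by \eqref{reg}, and the weight is constant on each part. A part is defined by congruences modulo $P(z)a_1\cdots a_n$, together with the condition that no other prime $p\in(z,y]$ divides an entry. Such a prime excludes a proportion at most $n/p$ of $\SL_d(\mathbb F_p)$.

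Apply the fundamental lemma of the sieve \cite[Lemma 6.3]{ik} in dimension $n$ with level $y^{10n}$. Its upper bound exceeds the expected density by at most an absolute factor, since the constant in the dimension condition tends to one as $z\to\infty$. All moduli are at most $P(z)y^{n(U_j+10)}\le X^{12d/C_1}$. For large $C_1$ the errors from Lemma \ref{l:equi} therefore sum to a negative power of $X$. We obtain
\begin{equation}\label{model}
I\ll\int w\ \sum_x\int F_x\cdot\E_\gamma\Big[\prod_i\one(x_i\gamma\equiv v_i)\prod\nu(\text{entry})\Big]+o(1),
\end{equation}
where now $\gamma$ is Haar distributed in $\SL_d(\widehat\Z)$.

For one prime $p\in(z,y]$ at a time, we replace the $n$ events ``$p$ divides the entry'' by independent events of probability $1/p$. Each event has probability at most $1/p$, and its occurrence multiplies the weight by a factor in $[1,2]$. If the $x_i$ are pairwise linearly independent modulo $p$, then any two of the events occur together with probability $O(p^{-2})$. The replacement then costs a factor $1+O_k(p^{-2})$. Otherwise it costs $1+O_k(1/p)$. Primes of the second kind divide a non-zero minor of size $O(h^2)$, so there are $O_k(\log h/\log z)$ of them. The total cost is $1+o(1)$, uniformly in $x$.

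The expectation now depends only on the $x_i\gamma$ modulo $P(z)$, and we extend the sum to all $x$. For fixed $g$ in the support of $F$, each class of $x_i$ modulo $P(z)$ has total weight $(h/P(z))^d(\int\psi_i+o(1))$ under $\psi_i(x_ig/h)$. So the entries become independent and uniform modulo $P(z)$ as well. As $\int F\le1$, the right side of \eqref{model} is at most
$$
\big(h^d(\E\nu)^{d'}\big)^k\int w\ \prod_i\Big(P(2R)^{-d}\int\psi_i\Big)+o(1).
$$
Now \eqref{goal} follows from \eqref{numean} and $h^d\rho^{d'}=1$.
\end{proof}

\section{Proof of Theorems \ref{th1} and \ref{th2}, part 3: A sampling lemma}

The next lemma turns upper bounds into identities. That invariance and regularity can force Poissonian behavior is a principle from the theory of line processes. It appears in Papangelou's work \cite{pap} on a conjecture of Davidson, and Kallenberg's lattice example \cite{kal} shows that some regularity is needed. Predicting a configuration from a random sample of it is an idea used by Katz and Trevisan \cite{kt} for locally decodable codes. The union bound over samples is in the spirit of the container method \cite{bms,st}.

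For each large integer $R$ let $S$ be a finite simple point process on a measure space $(Y,\mu)$. Let $W\subset Y$ be a random set, called a \emph{window}, which is independent of $S$. Let $W'$ be an independent copy of $W$, and let $\Phi(v,W)$ be a real function of $v\in Y$ and $W$.

\begin{lemma}\label{l:samp}
Let $0<a<b$ be fixed. Assume the following as $R\to\infty$.
\begin{enumerate}[(a)]
\item We have $\mu(Y)\ll R$ and $\E|S|^2\ll R^2$. For $1\le k\le R$ the $k$-th factorial moment measure of $S$ is at most $(CR^a)^k\mu^{\otimes k}$.
\item Every moment of $|S\cap W|$ is bounded, and so is the second moment of $\sum_{v\in S}|\Phi(v,W)|$. Moreover $\sup_v\E_W|\Phi(v,W)|\ll1/R$.
\item Uniformly for functions $g$ with $|g|\le1$,
$$
\int_Y\big|R\,\E_W[\Phi(v,W)g(W)]\big|^2\,d\mu(v)\ll R^{1-b}.
$$
\item We have $R\ \E\sum_{v\ne v'\in S}|\Phi(v,W)\Phi(v,W')|\,\one(v'\in W\cap W')\to0$.
\end{enumerate}
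Then for every fixed $m\ge1$
\begin{equation}\label{concl}
\E\sum_{v\in S}\Phi(v,W)\binom{|S\cap W\setminus\{v\}|}{m}\longrightarrow0.
\end{equation}
\end{lemma}

\begin{proof}
Fix a large $M$ and a small $\ve>0$. Put $\ve_1=\ve(b-a)/(2b)$ and $\pi_0=\ve^2\ve_1$. Form $T\subset S$ by keeping each point independently with probability $\pi_0$, and define
$$
g_T(W)=\pi_0^{-m}\binom{|T\cap W|}{m}\one(|T\cap W|\le M),\qquad \phi_T(v)=R\,\E_W[\Phi(v,W)g_T(W)].
$$
Condition on $S$, on $W$ and on $v\notin T$, and let $n=|S\cap W\setminus\{v\}|$. Then $g_T(W)$ has mean at most $\binom nm$, with equality if $n\le M$. By (b), the left side of \eqref{concl} therefore equals $I/(1-\pi_0)+O(1/M)$, where
$$
I=\frac1R\,\E\sum_{v\in S\setminus T}\phi_T(v).
$$

We first bound the corresponding second moment,
$$
\frac1R\,\E\sum_{v\in S\setminus T}\phi_T(v)^2=R\,\E\sum_{v\in S\setminus T}\Phi(v,W)\Phi(v,W')g_T(W)g_T(W').
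$$
Since $g_T\le(M/\pi_0)^m$, the terms in which $W\cap W'$ contains a point of $S\setminus\{v\}$ contribute $o(1)$ by (d). In the other terms $g_T(W)$ and $g_T(W')$ are conditionally independent. The product of their means is at most $|S\cap W|^{2m}+|S\cap W'|^{2m}$. So (b) gives
\begin{equation}\label{second}
\limsup_{R\to\infty}\frac1R\,\E\sum_{v\in S\setminus T}\phi_T(v)^2\ll1,
\end{equation}
with a constant independent of $M$ and $\ve$.

The set $\mathcal E_T=\{v\in Y:|\phi_T(v)|>\ve\}$ depends on $T$ alone. By (c), $\mu(\mathcal E_T)\le C'R^{1-b}$ for every finite set $T$, where $C'$ depends on $M$ and $\ve$. Let $u=\lceil\ve R\rceil$. Consider pairs $(T',U)$ of disjoint subsets of $S$ with $|T'|\le\ve_1R$, $|U|=u$ and $U\subset\mathcal E_{T'}$. By (a), their expected number is at most
$$
\sum_{k\le\ve_1R}(CR^a)^{k+u}\,\frac{\mu(Y)^k}{k!}\,\frac{(C'R^{1-b})^u}{u!}\le e^{O(R)}R^{a\ve_1R-(b-a)\ve R}.
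$$
This tends to zero. Also $\mathbb P(|T|>\ve_1R)\ll\pi_0/\ve_1=\ve^2$. Hence $S\setminus T$ has at least $u$ points in $\mathcal E_T$ with probability $O(\ve^2)+o(1)$. Since $\E|S|^2\ll R^2$, it follows that $\E|(S\setminus T)\cap\mathcal E_T|\ll\ve R$ for large $R$.

By \eqref{second} and the Cauchy--Schwarz inequality, the points in $\mathcal E_T$ contribute $O(\sqrt\ve)$ to $I$. The other points contribute $O(\ve)$. Let $\ve\to0$ and $M\to\infty$.
\end{proof}

We will combine this with R\'enyi's theorem: a simple point process on $\R$ is a Poisson process of intensity $\lambda$ if it avoids every finite union $B$ of bounded intervals with probability $e^{-\lambda|B|}$. From now on $B$ denotes such a union.

\section{Proof of Theorem \ref{th1}}

Let $X=N^2$, $d=2$ and $d'=1$, so that $\Delta=1/(\rho X)$ and $\cQ_N\subset\cT_2$. From every ray through the origin that meets $\cQ_N\times\Z$ take the shortest vector in that set, and call the resulting set $\cV$. For irrational $\alpha$, the small primitive distances are the small values of $\Delta|t(q)|$ with $q\in\cV$.

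Whether $q\in\cV$ depends only on $q_1$ and $\gcd(q)$. Each class of $q_2$ modulo $q_1$ contributes $\Delta/q_1$ to the intensity of the points $t(q)$. Their total intensity is therefore $\lambda_N=\Delta M(N)/2$. We have
$$
\sum_{n\in\cQ_N}\frac{\varphi(n)}n\le\frac{M(N)}2\le\#\cQ_N.
$$
By \eqref{small} most elements of $\cQ_N$ exceed $\eta X$ if $\eta$ is small. On these, $n/\varphi(n)\ll\sum_{e\mid n}1/e$ has bounded mean by \eqref{div}. Hence $M(N)\asymp\rho X$ and $\lambda_N\asymp1$. It remains to show that the points $t(q)$ converge to a Poisson process of intensity $\lim\lambda_N$ along every sequence on which this limit exists.

Remove from $\cV$ the vectors with $q_1<\eta X$, with $q_1$ not $j_0$-regular, or with $\gcd(q)>K$. This leaves a tame set $\cV'$. By \eqref{small}, \eqref{div} and Lemma \ref{l:reg}, the intensity removed can be made arbitrarily small. So it suffices to treat $\cV'$. Passing to a subsequence, we may assume that its intensity tends to some $\lambda$, and that $(\alpha,\Xi_X)$ converges in distribution to $(\alpha,\Xi)$. We forget $\alpha$ and the bounded coordinate $\xi$. Let $Z(B)$ be the number of points of $\Xi$ with $t\in B$.

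\subsection{The first two moments}
We claim that
\begin{equation}\label{var1}
\E Z(B)=\lambda|B|,\qquad\operatorname{Var}Z(B)\le\lambda|B|.
\end{equation}
Let $D=K_1!$ with $K_1\ge K$. Enlarge $\cV'$ by testing $\gcd(q_1,q_2,D)$ in place of $\gcd(q)$. This adds only vectors with $\gcd(q)>K_1$, which have intensity $O(K_1^{-3/4})+o(1)$. For given $q_1$, membership now depends only on $q_2$ modulo $D$.

If $q,q'$ are not proportional and $t(q),t(q')\in B$, then $0<|q_1q_2'-q_1'q_2|\ll1/\rho$. So we need only consider pairs with $g=\gcd(q_1,q_1')\ll1/\rho$. As $\alpha$ runs over $[0,D]$, the point $(q_1\alpha,q_1'\alpha)$ describes a closed geodesic in $(\R/D\Z)^2$ whose strands are $\asymp Dg/X$ apart. The probability that it lies in a given rectangle with sides $O(\Delta)$ is the normalized area plus $O(\Delta g/X)$. The areas add up to at most the square of the enlarged first moment. By \eqref{div}, the errors add up to
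$$
\ll_D\frac\Delta X\sum_{g\ll1/\rho}g\,\big(g^{-3/4}\rho X\big)^2\ll\rho^{1/2}.
$$
Letting $K_1\to\infty$, we find that the second factorial moment for $\cV'$ has upper limit at most $(\lambda|B|)^2$. Uniform integrability and Fatou's lemma give \eqref{var1}. We also note from \eqref{div} that, for a prime $\ell$, the points of $\Xi$ with $\ell\mid q_1$ have intensity $O(\ell^{-3/4})$.

\subsection{The higher moments}
Let $\ell$ be a prime and let $j$ be uniform in $\{0,\dots,\ell-1\}$. Then $\alpha'=(\alpha+j)/\ell$ is uniform in $[0,1]$. On vectors with $\ell\nmid q_1$, the map $q\mapsto(q_1,jq_1+\ell q_2)$ preserves $q_1$ and $\gcd(q)$. The value of $t$ at the image, for $\alpha$, is $\ell$ times the value at $q$, for $\alpha'$. Hence the number of points of $\Xi$ in
$$
W=\{(t,q):\ t\in\ell B,\ \ \ell\nmid q_1,\ \ q_2\equiv jq_1\bmod\ell\}
$$
has the same law as the number of points with $t\in B$ and $\ell\nmid q_1$.

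Now choose $\ell$ uniformly among the primes in $(R,2R]$. We apply Lemma \ref{l:samp} with
$$
Y=[-C_BR,C_BR]\times\prod_{R<\ell\le2R}\mathbb F_\ell^2,\qquad\Phi(v,W)=\one_W(v)-\frac1\ell\,\one(t\in\ell B,\ \ell\nmid q_1).
$$
Here $C_B$ is large, $\mu$ is Lebesgue measure times the uniform measure, and $S$ is the part of $\Xi$ in $Y$. Condition (a) holds with $a=1/5$ by Lemma \ref{l:sieve} and \eqref{var1}. Condition (b) follows from these and the equality in law.

For (c), fix $t$. Then $R\,\E_W[\Phi g]$ is an average over $\asymp R/\log R$ primes $\ell$ of bounded functions of $q\bmod\ell$. These are independent and have mean zero. So the integral in (c) is $O(\log R)$, and we may take $b=9/10$.

For (d), use Lemma \ref{l:sieve} with $k=2$. Windows with different primes contribute $\ll R\cdot R^{2/5}R^2\cdot R^{-4}$. Different windows with the same prime are disjoint. The case $W=W'$ has probability $O(R^{-2}\log R)$ and contributes $O(R^{-3/5}\log R)$.

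Thus \eqref{concl} holds. As $R\to\infty$, all moments of $|S\cap W|$ converge to those of $Z(B)$. By \eqref{var1} and the bound for points with $\ell\mid q_1$, the variable $\ell^{-1}\#\{v\in S:t\in\ell B,\ \ell\nmid q_1\}$ tends to $\lambda|B|$ in $L^2$. Omitting $v$ from the binomial coefficient changes the contribution of the second term of $\Phi$ by $O(1/R)$. So \eqref{concl} becomes
\begin{equation}\label{rec}
(m+1)\,\E\binom{Z(B)}{m+1}=\lambda|B|\ \E\binom{Z(B)}m\qquad(m\ge1).
\end{equation}
Together with \eqref{var1}, this shows that $Z(B)$ has the factorial moments of a Poisson variable of mean $\lambda|B|$. These determine its law. The points $t$ are distinct by Lemma \ref{l:sieve}, so R\'enyi's theorem completes the proof.\qed

\section{Proof of Theorem \ref{th2}}

The normalized gaps do not change when $\alpha$ is multiplied by a scalar. So we take $\alpha_d=1$ and regard $\alpha$ as a point of $(0,\infty)^{d-1}$. Let $X=N^{2/d}$ and $d'=d$, so that $\Delta/X=(\rho X)^{-d}$. Until the last step we work along a subsequence on which $\varpi_X$ converges, with $\varpi$ as in Lemma \ref{l:dil}.

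\subsection{The intensity}
Let $\beta\in(0,\infty)^d$ with $\beta_d=1$, and let $E>0$. Define
$$
\cA(\beta,E)=\Big\{q\in(\Z\setminus\{0\})^d:\ q_1>0,\ \ \sum_i\frac{\beta_i|q_i|}{\sigma(|q_i|)}\le EX\Big\}.
$$
Let $\cV(\beta,E)$ consist of the shortest vector of $\cA(\beta,E)$ on each ray. All $|q_i|$ lie in $\cT_A$ for a suitable $A$. For $y\in\R^d$ with $y_1>0$ put
$$
f(y)=\varpi^{\otimes d}\Big\{(\sigma_{i,r}):\ \sum_i\frac{|y_i|}{\sigma_{i,1}}\le1,\ \ \sum_i\frac{r|y_i|}{\sigma_{i,r}}>1\ \text{ for all rational }0<r<1\Big\},
$$
and put $f(y)=0$ otherwise. Then $(\rho X)^{-d}\sum_{q\in\cV(\beta,E)}\delta_{q/X}$ converges weakly to the measure with density $f(\beta_1y_1/E,\dots,\beta_dy_d/E)$. Indeed, by \eqref{small} and \eqref{div} we may ignore vectors with a small coordinate or a large common divisor. This leaves finitely many $r$, and then Lemma \ref{l:dil} applies, since the boundaries are null sets. The same holds for $\cA(\beta,E)$, without the conditions on $r<1$.

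Define
$$
\Lambda(\alpha)=\int_{\R^{d-1}}f(\xi,-\alpha\cdot\xi)\,d\xi,\qquad\Lambda_0=\Lambda(1,\dots,1).
$$
We claim that $\Lambda$ is continuous, and that $\Lambda_0\asymp1$ with constants independent of the subsequence.

If $n\le tX$ and $\sigma(n)>t$, then $n\in\cT_2$. So \eqref{small} gives $\varpi(\sigma_1>t)\ll t^{-1/10}$. For fixed marks, the admissible $\xi$ have volume $\ll\prod_i\sigma_{i,1}^{1-1/d}$, locally uniformly in $\alpha$. This bound is integrable, so $\Lambda\ll1$ locally, and the same is true for the analogue of $\Lambda$ for $\cA$. For fixed marks, the conditions defining $f$ cut out an interval on each ray. Its endpoints depend continuously on the ray away from the coordinate hyperplanes. Dominated convergence shows that $\Lambda$ is continuous.

For the lower bound, $\#\cQ_n\asymp n^2\rho(n)$ and \eqref{small} give $\varpi(\sigma_1\ge c_1)\ge c_1$ for an absolute $c_1>0$. Put $\eta=c_1/(2d^2)$. Then $\cA((1,\dots,1),1)$ has limiting density $\gg1$ in the region $y_1>0$, $\eta\le|y_i|\le2d\eta$. By \eqref{div} this remains true for its vectors with $\gcd(q)\le K$, if $K$ is a large constant. The shortest vector on the ray of such a $q$ is $rq$, where $r\le1$ has denominator at most $K$. Hence $\sum_rf(ry)\gg1$ almost everywhere in the region, the sum being over these $r$. Integration gives $\Lambda(\alpha)\gg1$ for almost all $\alpha$ near $(1,\dots,1)$, and the claim follows by continuity.

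\subsection{A fixed set of vectors}

\begin{lemma}\label{l:box}
Fix $\beta$ and $E$, and let $\alpha$ be uniform in a compact cube in $(0,\infty)^{d-1}$. Jointly with $\alpha$, the points $t(q)$ with $q\in\cV(\beta,E)$ converge in distribution to a process which, given $\alpha$, is Poisson of intensity
\begin{equation}\label{intens}
\frac{E^{d-1}}{\beta_1\cdots\beta_d}\,\Lambda\Big(\frac{\alpha_1}{\beta_1},\dots,\frac{\alpha_{d-1}}{\beta_{d-1}}\Big).
\end{equation}
\end{lemma}

\begin{proof}
For each $q$ we have $\mathbb P(t(q)\in B)\ll\Delta/|q|\le\Delta\prod_i|q_i|^{-1/d}$. By \eqref{small}, the vectors with some $|q_i|<\eta X$ contribute $O(\eta^{1/2})$ to the sum of these bounds. By Lemma \ref{l:reg} and \eqref{div} we can then pass to a tame subset $\cV'$ with an arbitrarily small loss. Along a further subsequence, $\cV'$ has a bounded limiting density $f'$ and $(\alpha,\Xi_X)$ converges to some $(\alpha,\Xi)$. We forget the marks $q$. The function $\lambda(\alpha)=\int f'(\xi,-\alpha\cdot\xi)\,d\xi$ is as close to \eqref{intens} in $L^1$ as we wish. So it suffices to show that, given $\alpha$, the coordinates $t$ of $\Xi$ form a Poisson process of intensity $\lambda(\alpha)$.

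\emph{The first two moments.} Let $w\ge0$ be continuous and supported in the cube, and let $\psi\ge0$ be piecewise continuous with compact support. Under $w(\alpha)d\alpha$, the linear form $\alpha\cdot\xi$ has a density that is jointly continuous in its argument and in $\xi\ne0$. Since $\Delta/X=(\rho X)^{-d}$, weak convergence and Fubini's theorem give
\begin{equation}\label{first}
\int w(\alpha)\sum_{q\in\cV'}\psi(t(q))\,d\alpha\longrightarrow\int\psi\ \int w(\alpha)\lambda(\alpha)\,d\alpha.
\end{equation}
The same argument applies to the joint density of $(\alpha\cdot\xi,\alpha\cdot\xi')$ when $|\xi\wedge\xi'|\ge\ve$. So such pairs contribute at most $(\int\psi)^2\int w\lambda^2+o(1)$ to the second factorial moment.

Now consider pairs $q\ne q'$ for which $t(q)$ and $t(q')$ can both be bounded. Then $|q\wedge q'|\ll X^2|\xi\wedge\xi'|+\Delta X$. As $q\wedge q'\ne0$ and $\Delta X\to0$, we have $\xi\wedge\xi'\ne0$. If $|\xi\wedge\xi'|\asymp\vartheta$, the pair contributes $O(\Delta^2/(\vartheta X^2))$, and $|q\wedge q'|\ll\vartheta X^2$. We count such pairs in two ways.

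Given $q$ and $q_1'$, each other coordinate of $q'$ lies in an interval of length $O(\vartheta X)$. For $\vartheta\ge1/\log X$, \eqref{div} therefore gives $O(\vartheta^{d-1}(\rho X)^{2d})$ pairs. For smaller $\vartheta$, fix $q_1,q_1'$ and let $g$ be their greatest common divisor. The minors $q_1q_i'-q_1'q_i$ are multiples of $g$ and are not all zero, so $g\ll\vartheta X^2$. Each value of a minor arises from $O(g)$ pairs $(q_i,q_i')$. This gives $O(\vartheta^{d-1}X^{2d})$ pairs. Summing over dyadic $\vartheta\le\ve$, we get a contribution
$$
\ll\ve^{d-2}+\rho^{-2d}(\log X)^{2-d}=\ve^{d-2}+o(1),
$$
because $2dc<d-2$. By uniform integrability and Fatou's lemma, for almost every $\alpha$,
\begin{equation}\label{var2}
\E\Big[\sum_{\Xi}\psi(t)\,\Big|\,\alpha\Big]=\lambda(\alpha)\int\psi,\qquad\operatorname{Var}\Big[\sum_\Xi\psi(t)\,\Big|\,\alpha\Big]\le\lambda(\alpha)\int\psi^2.
\end{equation}

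\emph{The higher moments.} For fixed $\omega\in\R^{d-1}$, replacing $\alpha$ by $\alpha+\omega\Delta/X$ moves $\alpha$ by $o(1)$ and changes its law by $o(1)$ in total variation. So the conditional law of $\Xi$ given $\alpha$ is invariant under the shears $(\xi,t)\mapsto(\xi,t+\omega\cdot\xi)$. We condition on $\alpha$ from now on.

Let $\omega$ be uniform in $[-R,R]^{d-1}$, and put $H=R^{1/10}$. Fix $\psi_0\in C_c^\infty(\R)$ with integral one and with vanishing moments of orders $1,\dots,d$. Put $\psi_H(t)=\psi_0(t/H)/H$ and $\kappa=\one_B-\one_B*\psi_H$. We apply Lemma \ref{l:samp} with
$$
W=\{(\xi,t):t+\omega\cdot\xi\in B\},\qquad\Phi((\xi,t),W)=\kappa(t+\omega\cdot\xi).
$$
Here $Y=\mathcal D\times[-C_BR,C_BR]$, where $\mathcal D=\{\xi:\eta\le|\xi_i|\le A^2\}$ and $C_B$ is large. The measure $\mu$ is Lebesgue measure, and $S=\Xi\cap Y$. Condition (a) holds with $a=d/5$ by Lemma \ref{l:sieve}. Condition (b) follows from that lemma, shear invariance and $\|\kappa\|_1+\|\kappa\|_\infty\ll1$.

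For (c), regard $g$ as a function of $\omega$ that vanishes outside the cube. The function $t\mapsto\int\kappa(t+\omega\cdot\xi)g(\omega)\,d\omega$ has Fourier transform $\widehat\kappa(u)\widehat g(-u\xi)$, and $\widehat\kappa(u)\ll\min(1,|Hu|^d)$. By Plancherel's theorem, first in $t$ and then in $\omega$, the integral in (c) is
$$
\ll R^{2}R^{2-2d}\,\|g\|_2^2\int|\widehat\kappa(u)|^2|u|^{1-d}\,du\ll R\,(H/R)^{d-2}.
$$
So (c) holds with $b=9(d-2)/10$, and $b>d/5$ because $d\ge3$.

For (d), note that $\int_{\mathcal D}\int|\kappa(t)\kappa(t+\omega\cdot\xi)|\,dt\,d\xi\ll(1+|\omega|)^{-1}$, and likewise with $\one_B$ in place of $\kappa$. The second factorial moment measure of $\Xi$ has bounded density. So the expression in (d) is $\ll R\,\E(1+|\omega-\omega'|)^{-2}\ll R^{-1}\log R$.

Let $Z(B)$ be the number of points of $\Xi$ with $t\in B$. By shear invariance, \eqref{concl} holds with $\omega=0$. Apply \eqref{var2} to the positive and negative parts of $\one_B*\psi_H$. Since $\one_B*\psi_H\ll1/H$, the sum $\sum_\Xi(\one_B*\psi_H)(t)$ tends to $\lambda(\alpha)|B|$ in $L^2$. We obtain \eqref{rec} with $\lambda=\lambda(\alpha)$, and conclude as before by R\'enyi's theorem.
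\end{proof}

\subsection{Completion of the proof}
By Weyl's law, $2\lambda_N\sim E(\alpha)X$ locally uniformly in $\alpha$, where $E(\alpha)=c_d(\alpha_1\cdots\alpha_d)^{1/d}$ for a constant $c_d>0$. Let $\alpha$ be uniform in a cube of small side $\ve$ centered at $\beta$. Almost surely $\alpha_1,\dots,\alpha_d$ are linearly independent over $\mathbb Q$. A difference of eigenvalues then has the form $\Delta|t(q)|$, with $q_i=m_i^2-m_i'^2$, for a unique $\pm q$. Two differences have a rational ratio exactly when their vectors are proportional.

We consider only $q$ with $|t(q)|$ below a fixed bound. The expected number of those with a zero coordinate is $O(\Delta X^{d-2})=o(1)$. For any other $q$, the lowest pair of eigenvalues that realizes it has sum $\sum_i\alpha_i|q_i|/\sigma(|q_i|)$, and its two members differ by $o(1)$. So, up to sign, the vectors realized among the first $N$ eigenvalues lie between the two sets $\cA(\beta,(1\pm C\ve)E(\beta))$.

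The first moment computation \eqref{first} applies to these sets too, and the resulting intensity is proportional to $E^{d-1}$. Hence, with probability $1-O(\ve)-o(1)$, no relevant vector lies in one set and not in the other. On this event the small primitive differences are exactly those coming from $\cV(\beta,E(\beta))$, because passing to a shorter vector on a ray decreases $|t|$.

Now apply Lemma \ref{l:box}, approximate the law of $\alpha$ by a mixture of uniform laws on small cubes, and use the continuity of $\Lambda$. Passing from $t$ to $|t|$ doubles the intensity. We find that the primitive differences, multiplied by
$$
\frac{2c_d^{d-1}\Lambda_0}{\Delta\,(\alpha_1\cdots\alpha_d)^{1/d}},
$$
converge along our subsequence to a Poisson process of intensity one.

Finally, define $M_d(N)$ by requiring that $(\log2)/M_d(N)$ be a median of $\delta_{\min}^{(\alpha)}(N)/(\alpha_1\cdots\alpha_d)^{1/d}$ for $\alpha$ uniform in $[1,2]^d$. Along our subsequence $\Delta M_d(N)\to2c_d^{d-1}\Lambda_0\asymp1$. Every sequence of values of $N$ has a subsequence of this kind. This proves both $M_d(N)\asymp1/\Delta\asymp N^{2-2/d}\rho(N)^d$ and the convergence along all $N$.\qed

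\subsection{Comments on the proof}\label{s:comm}
For the two-dimensional billiard the argument stops at condition (c) of Lemma \ref{l:samp}. The shears then form a one-parameter group, so each point lies in essentially one window, and the exponent $b$ drops to zero. The maps $\alpha\mapsto(\alpha+j)/\ell$ used for the squares are not available either, because now both $q_1$ and $q_2$ are restricted. We expect Theorem \ref{th2} to hold for $d=2$, but we have no proof.

\end{document}
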